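\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem,stmaryrd,fullpage,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Vb}{\underline{V}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sop}{\mathcal{S}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\bb}[1]{\llbracket #1\rrbracket}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Large time well-posedness in a stratified shallow ocean]{Large time well-posedness of the Euler equations in a stably stratified shallow ocean, and the sharp pycnocline limit}
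\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study internal waves governed by the incompressible Euler equations between a flat bottom and a rigid lid. We prove that a Sobolev perturbation of size $\epsilon$ of any smooth stable stratification exists, and stays of size $\epsilon$, during a time of order $1/\epsilon$, uniformly in the shallowness parameter $\mu\in(0,1]$. We need neither the Boussinesq approximation, nor a constant buoyancy frequency, nor well-prepared data. The known lifespan was $\sqrt\mu/\epsilon$ with these three assumptions, and at most of order one without them. As a consequence, general two-dimensional long waves split into vertical modes which obey uncoupled Korteweg--de Vries equations, and the time scale $1/\epsilon$ is optimal for our bounds. The main estimate also applies to a pycnocline of thickness $\delta\gg\epsilon^2$. It justifies the two-layer shallow water equations in Sobolev spaces as $\delta,\mu\to0$, without diffusion or surface tension.
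\end{abstract}
\maketitle

\section{Introduction}

\subsection{General setting}
Consider an ideal incompressible fluid under gravity in $\R^d\times(0,1)$, with $d\in\{1,2\}$. Let $V$ and $w$ be its horizontal and vertical velocities, and let $\mu\in(0,1]$ be the squared ratio of the depth to the horizontal scale. With $D$ the material derivative and $\nabla=\nabla_x$, the dimensionless Euler equations are
\[
\rho DV+\nabla p=0,\qquad \mu\rho Dw+\partial_zp+\rho=0,\qquad D\rho=0,\qquad \nabla\cdot V+\partial_zw=0,
\]
with $w=0$ on the walls. We assume that the fluid is foliated by material surfaces $z=r+\eta(t,x,r)$, $r\in[0,1]$, which include the two walls and carry the density $\varrho(r)>0$. The label $r$ increases upwards, and $\varrho$ is smooth and non-increasing. We set
\[
n:=-\varrho'\ge0,\qquad h:=1+\partial_r\eta .
\]
In the isopycnal coordinates $(x,r)\in S:=\R^d\times(0,1)$ one has $D=\partial_t+V\cdot\nabla$. Let $\psi$ be the deviation of the Montgomery potential $p+\varrho z$ from its value at rest. The equations become
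\begin{equation}\tag{$E$}\label{E}
\left\{\begin{aligned}
\varrho\,(DV+\mu\,Dw\,\nabla\eta)+\nabla\psi&=0,\\
\mu\varrho h\,Dw+\partial_r\psi+n\eta&=0,\\
D\eta&=w,\\
\partial_th+\nabla\cdot(hV)&=0,
\end{aligned}\right.\qquad \eta_{|r=0}=\eta_{|r=1}=0 .
\end{equation}
Up to the choice of unknowns, this is the system studied in \cite{F}. Every smooth shear flow $(V,w,\eta)=(\Vb(r),0,0)$ is a solution, and by Galilean invariance we take $\Vb(0)=0$. Initial data are always assumed to satisfy the constraints
\begin{equation}\tag{H.1}\label{H1}
\eta=w=0\ \text{ on the walls},\qquad \partial_rw=\partial_rV\cdot\nabla\eta-h\,\nabla\cdot V ,
\end{equation}
which hold at all times for solutions of \eqref{E}. The horizontal vorticity is represented by
\begin{equation}\label{Omega}
\Omega:=\partial_r(\varrho V)+\mu\,\partial_r(\varrho w)\nabla\eta-\mu\varrho h\nabla w .
\end{equation}

\subsection{Time scales and earlier work}
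Nonlinear effects on a wave of amplitude $\epsilon$ become of leading order after a time $1/\epsilon$. To justify weakly nonlinear long wave models, one needs solutions on this time scale with bounds that are uniform as $\mu\to0$. For surface waves this was achieved by Alvarez-Samaniego and Lannes \cite{AL}.

For a continuous stratification, Desjardins, Lannes and Saut \cite{DLS} reached the time $\sqrt\mu/\epsilon$. They assume that $\Vb=0$, that the buoyancy frequency is constant and that the data are well prepared at the walls, and they make the Boussinesq approximation. In the Korteweg--de Vries (KdV) regime $\mu\sim\epsilon$, this time is only $\epsilon^{-1/2}$. Fradin \cite{F} removed these assumptions. For $\epsilon\le\sqrt\mu$ and $|\Vb'|_{L^\infty}\le\sqrt\mu$, he obtained a time of order
\begin{equation}\label{old}
\Big(1+\frac{\epsilon}{\sqrt\mu}+\frac{|\Vb'|_{L^\infty}}{\sqrt\mu}\Big)^{-1},
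\end{equation}
which does not grow as $\epsilon\to0$, and he raised the question of the large time dynamics of unprepared data. Bianchini and Duch\^ene \cite{BD} obtained bounds uniform in $\mu$ in the presence of thickness diffusion. Without diffusion, the hydrostatic limit fails near some stably stratified shear flows \cite{BCE}.

A second problem, emphasized in \cite{DLS,F}, is to derive the two-layer shallow water equations when $\mu$ and the thickness $\delta$ of a pycnocline both vanish. This was done in \cite{ABD} starting from hydrostatic equations with diffusion. For the Euler equations, the computations in \cite{F2} indicate that Kelvin--Helmholtz instabilities rule out an unconditional result in Sobolev spaces.

\subsection{Main results}
We use the norms
\[
\|f\|_{s,0}:=\|f\|_{L^2_rH^s_x},\qquad \|f\|_{s,1}:=\|f\|_{s,0}+\|\partial_rf\|_{s,0},\qquad \|f\|_{s,\infty}:=\|f\|_{L^\infty_rH^s_x}.
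\]
Below, $s_*$ and $\ell$ are absolute integers, which we do not try to optimize.

\begin{theorem}\label{T1}
Let $d\in\{1,2\}$, let $s\ge s_*$ be an integer, and assume that $n>0$ on $[0,1]$. There exist $\epsilon_0,\tau_*,C>0$, depending only on $s$ and $\varrho$, such that the following holds for all $\mu\in(0,1]$ and $\epsilon\in(0,\epsilon_0]$. If
\begin{equation}\tag{H.2}\label{H2}
|\Vb'|_{W^{1,\infty}}+\|(V_\ini-\Vb,\sqrt\mu\,w_\ini,\eta_\ini)\|_{H^{s+\ell}(S)}\le\epsilon,
\end{equation}
then \eqref{E} has a unique solution with $(V-\Vb,w,\eta)\in C^0([0,\tau_*/\epsilon];H^{s+\ell}(S))$, and
\begin{equation}\label{bound}
\tfrac12\le h\le2,\qquad \|(V-\Vb,\eta)(t)\|_{s,1}\le C\epsilon\qquad\text{for }0\le t\le\tau_*/\epsilon .
\end{equation}
\end{theorem}

\begin{remark}
For a perturbation of size $\epsilon$ of a weak shear flow, the lifespan is thus at least of order $(\epsilon+|\Vb'|_{W^{1,\infty}})^{-1}$. Compared with \eqref{old}, the term $1$ and the factors $1/\sqrt\mu$ are both removed, and no relation between $\epsilon$ and $\mu$ is needed. On the other hand, we require many more derivatives than \cite{F}. The uniform bound concerns fewer horizontal derivatives than the data have, and only one vertical derivative.
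\end{remark}

We next describe these solutions when $d=1$. Let $c_1>c_2>\dots\to0$ and $\phi_m$ be the long wave speeds and vertical modes:
\[
(\varrho\phi_m')'+c_m^{-2}n\phi_m=0,\qquad \phi_m(0)=\phi_m(1)=0,\qquad \int_0^1n\phi_m^2=1 .
\]
Put $c_{-m}=-c_m$ and $\phi_{-m}=\phi_m$. For $m\neq0$, let $U_m$ be the global solution of Benney's KdV equation \cite{Be}
\begin{equation}\label{kdv}
\partial_tU_m+c_m\partial_xU_m+\frac32c_m^3\Big(\int_0^1\varrho\,\phi_m'^{\,3}\Big)U_m\partial_xU_m+\frac\mu2c_m^3\Big(\int_0^1\varrho\,\phi_m^2\Big)\partial_x^3U_m=0,
\end{equation}
with $U_m(0)=\frac12\int_0^1(n\eta_\ini\phi_m+c_m\varrho V_\ini\phi_m')\,dr$.

\begin{corollary}\label{C1}
In Theorem \ref{T1}, let $d=1$, $\Vb=0$ and $\mu\le\epsilon$. As $\epsilon\to0$, uniformly in $\mu$ and in the data,
\[
\sup_{0\le t\le\tau_*/\epsilon}\Big(\Big\|\eta-\sum_{m\ne0}U_m\phi_m\Big\|_{L^2(S)}+\Big\|V-\sum_{m\ne0}c_mU_m\phi_m'\Big\|_{L^2(S)}\Big)=o(\epsilon).
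\]
Moreover, if $\int_0^1\varrho\,\phi_m'^{\,3}\neq0$ for some $m$, as is the case for $\varrho=e^{-r}$, then Theorem \ref{T1} is false for large $\tau_*$, whatever the choice of $C$ and $\epsilon_0$.
\end{corollary}

Our last result is uniform with respect to the density profile. Fix $\rho_1>\rho_2>0$ and $r_0\in(0,1)$. With $H_1=r_0+\zeta$ and $H_2=1-r_0-\zeta$, the two-layer shallow water equations are
\begin{equation}\label{two}
\left\{\begin{aligned}
&\partial_t\zeta+\partial_x(H_1V_1)=0,\qquad H_1V_1+H_2V_2=0,\\
&\partial_t(\rho_1V_1-\rho_2V_2)+\partial_x\big(\tfrac12\rho_1V_1^2-\tfrac12\rho_2V_2^2+(\rho_1-\rho_2)\zeta\big)=0 .
\end{aligned}\right.
\end{equation}
Near rest, they form a strictly hyperbolic system for $(\zeta,\rho_1V_1-\rho_2V_2)$.

\begin{theorem}\label{T2}
Let $d=1$, $\Vb=0$ and $T_0\ge1$. There exist $c,C>0$, depending only on $\rho_1,\rho_2,r_0,T_0$, with the following property. Let $\mu\in(0,1]$, and let $\varrho$ be any smooth non-increasing profile with $\varrho(0)=\rho_1$ and $\varrho(1)=\rho_2$. Consider data in $H^\infty(S)$ such that $\Omega_\ini=n\Theta_\ini$ with $\Theta_\ini\in H^\infty(S)$, and
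\begin{equation}\tag{H.3}\label{H3}
\|(V_\ini,\partial_r\eta_\ini,\Theta_\ini)\|_{s_*+\ell,\infty}\le\epsilon,\qquad \epsilon^2\max n\le c .
\end{equation}
Then the solution of \eqref{E} exists on $[0,T_0]$ and satisfies $\|(V,\partial_r\eta)\|_{s_*,\infty}\le C\epsilon$. Let $(\zeta,V_1,V_2)$ solve \eqref{two} with $\zeta=\eta_{|r=r_0}$ and $\rho_1V_1-\rho_2V_2=\rho_1V_{|r=0}-\rho_2V_{|r=1}$ at $t=0$. Then
\[
\sup_{[0,T_0]}\big|(\eta_{|r=r_0}-\zeta,\ V_{|r=0}-V_1,\ V_{|r=1}-V_2)\big|_{H^2(\R)}\le C\epsilon(\mu+\delta),\qquad \delta:=\int_0^1|r-r_0|\,n\,dr .
\]
\end{theorem}

\begin{remark}
The layers may be exactly homogeneous. The condition on $\Omega_\ini$ then makes them irrotational, and it holds for any disturbance released from rest. For a pycnocline with $\max n\sim1/\delta$, the second condition in \eqref{H3} says that the Richardson number $\delta/\epsilon^2$ is large. It plays the part that the criterion of Lannes \cite{La} plays for interfaces with surface tension. When $\epsilon^2\ll\delta\ll\epsilon$ and $\mu\ll\epsilon$, the error is $o(\epsilon^2)$, so that the quadratic terms of \eqref{two} are justified.
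\end{remark}

\subsection{Perspectives}
Three questions are left open. Theorem \ref{T1} does not cover shear flows of order one, even under the Miles--Howard criterion. Theorem \ref{T2} concerns bounded time intervals and does not reach the time $1/\epsilon$. Finally, we do not prove that the condition $\epsilon^2\max n\le c$ is necessary.

\subsection{Structure of the proof and plan of the paper}
The factor $1/\sqrt\mu$ in \eqref{old} comes from the work of the shear on short waves. The shear changes their energy, but it nearly preserves their action, that is, their energy divided by their intrinsic frequency \cite{BG}. We therefore measure short waves in $H^{-1/2}$ in time along particle paths. The half power comes from Howard's proof \cite{Ho} of the Miles--Howard criterion for normal modes of parallel flows. Lemma \ref{L:lin} adapts it to non-parallel, time-dependent flows.

The term $1$ in \eqref{old} comes from vertical derivatives, which do not commute with the linearized system. In the spirit of \cite{BM}, we replace them by functions of an elliptic operator that does. Without compatibility conditions at the walls, this only controls $\partial_r(V,\eta)$ in a Besov space $B^{1/2}_{2,\infty}$, which just fails to embed in $L^\infty$. The resulting logarithm costs a finite number of horizontal derivatives, as in the losing estimates of \cite{BC}. One vertical derivative is enough because \eqref{E} has no vertical advection.

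Section \ref{S2} bounds time derivatives and vorticity. Section \ref{S3} contains the two energy estimates, and Section \ref{S4} concludes the proofs. Appendices \ref{A} and \ref{B} gather commutator estimates and facts on Besov spaces.

\subsection{Notations}
\begin{itemize}[leftmargin=*]
\item Subscripts $t,x,r$ denote derivatives, $\|\cdot\|$ is the norm of $L^2(S)$, $\nabla_\mu=(\sqrt\mu\nabla,\partial_r)$ and $\langle t\rangle=(1+t^2)^{1/2}$. Derivatives $\partial^\alpha$ are horizontal. We set $a:=Dw$.
\item The $H^s(\R^d)$ norm of $c+f$, with $c$ constant and $f\in H^s$, means $|c|+|f|_{H^s}$. Thus the norms of $V$ include the contribution of $\Vb$.
\item The absolute integer $k_0\ge4$ is the number of time derivatives needed in Lemma \ref{A1}. The letter $\kappa$ counts lost horizontal derivatives. It may increase finitely many times, and depends only on $k_0$. We choose $\ell$ after $\kappa$, and then $s_*$ large in terms of both.
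\item We write $\Delta_j$, $j\ge0$, for the horizontal Littlewood--Paley blocks, with spectrum in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$ if $j\ge1$. For a given $j$, $f_j:=\Delta_jf$ and $\tilde f:=\sum_{|i-j|\le3}f_i$.
\item Except in Lemma \ref{L:cont}, constants never depend on $\epsilon$, $\mu$ or $j$.
\end{itemize}

\section{Pressure and vorticity estimates}\label{S2}

\subsection{Time derivatives}
We first eliminate the pressure, uniformly in $\mu$ and in the profile.

\begin{lemma}\label{L:time}
Consider a solution of class $C^0([0,T];H^{\s+2})$, with $\s\ge\kappa+2$. Assume that at some time $\|(V,\eta)\|_{\s,\infty}\le\m\le1$, $\|\eta_r\|_{\s,\infty}\le\Lambda$ and $h\ge1/\Lambda$. Then, at that time,
\[
\|\partial_t^k(V,w,\eta,\partial_t\eta_r)\|_{\s-\kappa,\infty}\le C\m\qquad(0\le k\le k_0),
\]
where $C$ depends only on $\s,\Lambda,\varrho(0),\varrho(1)$.
\end{lemma}

\begin{proof}
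Call a function \emph{known} if it is $O(\m)$ in $L^\infty_rH^{\s-\kappa}_x$. Suppose that $\partial_t^i(V,\eta)$ is known for $0\le i\le k$, and $\partial_t^i\eta_r$ for $1\le i\le k$. The identities
\begin{equation}\label{etat}
\partial_t\eta_r=-\nabla\cdot(hV),\qquad \eta_t=-\nabla\cdot\int_0^rhV,\qquad w=\eta_t+V\cdot\nabla\eta
\end{equation}
show that $\partial_t^{k+1}(\eta,\eta_r)$ and $\partial_t^kw$ are known.

The field $(P,\vartheta):=\partial_t^{k+1}(hV,\eta_t)$ is divergence-free and tangent to the walls. Let $Z:=\vartheta+\nabla\eta\cdot P/h$. Up to known terms, $\partial_t^{k+1}V=P/h$ and $\partial_t^ka=Z$. Hence
\[
\varrho\,(P/h+\mu Z\nabla\eta)+\nabla\partial_t^k\psi=F,\qquad \mu\varrho hZ+\partial_r\partial_t^k\psi=-n\,\partial_t^k\eta+\mu G,
\]
with $F,G$ known. Apply $\partial^\alpha$ and test against $\partial^\alpha(P,\vartheta)$. The pressure disappears, and the principal quadratic form $\varrho(|P|^2/h+\mu hZ^2)$ is equivalent to $|P|^2+\mu\vartheta^2$. Since $\vartheta=-\nabla\cdot\int_0^rP$ and $\int n\le\varrho(0)$, the buoyancy contributes at most $C\m\|\partial^\alpha P\|$ after a horizontal integration by parts. By induction on $|\alpha|$, we get $\|P\|_{\s-\kappa,0}\lesssim\m$. Therefore $\vartheta$ is known.

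The two equations now bound $\nabla\partial_t^k\psi$ in $L^2_rH^{\s-\kappa}_x$ and its $r$-derivative in $L^1_rH^{\s-\kappa}_x$. So $\nabla\partial_t^k\psi$ is known. By the first equation, so is $(I+\mu\nabla\eta\otimes\nabla\eta)P/h$, and hence $\partial_t^{k+1}V$.
\end{proof}

\subsection{The vorticity}
Inserting \eqref{H1} in \eqref{Omega} gives
\begin{equation}\label{Vr}
\varrho\,(I+\mu\nabla\eta\otimes\nabla\eta)V_r=\Omega+n(V+\mu w\nabla\eta)+\mu\varrho h\big(\nabla w+(\nabla\cdot V)\nabla\eta\big).
\end{equation}
Cross-differentiating the momentum equations gives $\partial_r(\varrho DV)+\mu\partial_r(\varrho a)\nabla\eta-\mu\varrho h\nabla a=n\nabla\eta$. Consequently
\begin{equation}\label{DOmega}
D\Omega=n\nabla\eta-\varrho V_r\cdot\nabla V+\mu\partial_r(\varrho w)D\nabla\eta-\mu\varrho(V_r\cdot\nabla w)\nabla\eta+\mu\varrho h\Big((\nabla\cdot V)\nabla w+\sum_l\partial_lw\nabla V_l\Big),
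\end{equation}
where $D\nabla\eta=\nabla w-\sum_l\partial_l\eta\nabla V_l$. With \eqref{H1}, these identities have the form
\begin{equation}\label{struct}
\Omega=\partial_r(\varrho V)-\mu\varrho\nabla w+G_1,\qquad D\Omega=n\nabla\eta+G_2,\qquad G_i=g_iV_r+g_i'\eta_r+g_i''.
\end{equation}
Here $g_i,g_i',g_i''$ are polynomials in $w,\nabla w,\nabla V,\nabla\eta$, with coefficients smooth in $r$ and without constant term. The $g_i''$ are at least quadratic, and \emph{the $g_i'$ vanish on the walls}. If $d=1$, \eqref{DOmega} reduces to
\begin{equation}\label{Om1}
\Omega_t+(V\Omega)_x=n\,\big(\eta-\tfrac12V^2-\tfrac\mu2w^2\big)_x .
\end{equation}

\begin{lemma}\label{L:vort}
Assume \eqref{H2} and let $s\le\s\le s+\ell-4$. Suppose that $\epsilon+\|(V,\eta)(t)\|_{\s,1}\le\m(t)\le1$ on $[0,T]$, and set $\Lambda:=\sup\m+\int_0^T\m$. Then $h\ge1/C$ and, for $k\le k_0$,
\[
\|(V_r,\eta_r)\|_{\s-\kappa,\infty}\le C\Lambda,\qquad \|\partial_t^k(V,w,\eta,\partial_tV_r,\partial_t\eta_r)\|_{\s-\kappa,\infty}\le C\m(t).
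\]
The constant depends only on $\s$, $\varrho$ and an upper bound for $\Lambda$.
\end{lemma}

\begin{proof}
For each $r$, the transport equation $D\eta_r=-(1+\eta_r)\nabla\cdot V$ gives the bounds on $h$ and $\eta_r$. Lemma \ref{L:time} then applies. By \eqref{Vr}, equation \eqref{DOmega} is a linear transport equation for $\Omega$, whose coefficients and source are $O(\m)$ in $L^\infty_rH^{\s-\kappa}_x$. Hence $\Omega=O(\Lambda)$ in this space. Differentiating the equation in time gives $\partial_t^{k+1}\Omega=O(\m)$ by induction. We conclude with \eqref{Vr}.
\end{proof}

For fixed $\mu$, system \eqref{E} is locally well posed in $H^k(S)$ for $k\ge4$, see \cite[Proposition 4.1]{F}. By the standard tame estimates for the Euler equations, the solution persists in $H^k$ as long as its $H^4$ norm and $1/h$ are bounded.

\begin{lemma}\label{L:cont}
If $1/h$ and $\|(V,\eta,V_r,\eta_r)\|_{s-\kappa,\infty}$ are bounded on a finite interval $[0,T)$, the solution extends beyond $T$.
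\end{lemma}

\begin{proof}
Suppose that $(V,\eta)$ is bounded in $W^{k,\infty}_rH^{\s}_x$ for some $k\ge1$. By \eqref{etat}, the same holds for $w$ with $\s-1$ in place of $\s$. Apply $\partial_r^k$ to the equation for $\eta_r$, and then to \eqref{DOmega} with $V_r$ given by \eqref{Vr}. This yields linear transport equations for $\partial_r^k\eta_r$ and then $\partial_r^k\Omega$, with bounded coefficients and sources. So $(V,\eta)$ is bounded in $W^{k+1,\infty}_rH^{\s-\kappa}_x$. Three iterations bound $(V-\Vb,w,\eta)$ in $H^4(S)$.
\end{proof}

\section{A priori energy estimates}\label{S3}

\subsection{Statement of the results}
The first estimate serves for both theorems. It involves an amplitude $b$, a growth rate $\nu$ and a small number $\tau$, with
\[
0<b\le\nu\le\tau\le1,\qquad T\le\tau/\nu .
\]
Set $N(r):=(n+\mu\nu^2)^{1/2}$ and $\mathbf c:=(\eta_r,V_r/N)$. Note that $\int_0^1N^2\le\varrho(0)+1$. Let $s'\ge k_0+6$ and $4\le\sigma\le2s'-8$ be integers, and let $M\ge1$. We assume that
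\begin{equation}\tag{H.4}\label{H4}
b\,(n+\sqrt\mu)\le M\nu N,\qquad \|(V,\eta_r)(0)\|_{\sigma+2,\infty}\le Mb .
\end{equation}
In particular $bN\le M\nu$. We also assume that on $[0,T]$, for $0\le k\le k_0$,
\begin{equation}\tag{H.5}\label{H5}
\|\partial_t^k(V,w,\eta)\|_{s',\infty}\le Mb,\qquad \|\partial_t^{k+1}\mathbf c\|_{s',\infty}\le M\nu,\qquad \|\mathbf c\|_{s',\infty}\le M\tau,
\end{equation}
and that for every integer $L\ge1$ one can write $\mathbf c=\mathbf c^<+\mathbf c^>$ with
\begin{equation}\tag{H.6}\label{H6}
\|(\mathbf c^<,\partial_t\mathbf c^<)\|_{s',\infty}\le M\min(\nu L,\tau),\qquad \|(1+N^2)\,\mathbf c^>\|_{s',0}\le M\nu2^{-L}.
\end{equation}

\begin{proposition}\label{P:high}
There exist $\tau_0,C>0$, depending only on $M,s',\varrho(0),\varrho(1)$, such that if $\tau\le\tau_0$, every solution of class $C^0([0,T];H^{\sigma+4})$ satisfying \eqref{H4}--\eqref{H6} obeys
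\[
\sup_{[0,T]}\|(V-\Vb,N\eta)\|_{\sigma-3,0}^2+\int_0^T\|(V-\Vb,N\eta)\|_{\sigma-3,0}^2\,dt\le C\,\frac{b^2}{\nu}.
\]
\end{proposition}

The point is that $\sigma$ may be much larger than $s'$. The second estimate gives vertical regularity. Define
\[
\|f\|_{\B}:=\sup_{\lambda\ge1}\ \inf_{f_1\in H^1(S)}\big(\lambda^{1/2}\|f-f_1\|+\lambda^{-1/2}\|(f_1,\nabla_\mu f_1)\|\big),
\]
and define $\|f\|_{\B_0}$ in the same way with $f_1\in H^1_0(S)$. The norms of $\B^s$ and $\B_0^s$ are the sums of these norms of $\partial^\alpha f$ over $|\alpha|\le s$. We set
\[
\mathcal N(t):=\|(V-\Vb,\eta)\|_{s+3,0}+\|V_r-\Vb'\|_{\B_0^s}+\|\eta_r\|_{\B^s}.
\]
Fix $\kappa_1:=\kappa+6$, with $\kappa$ as in Lemma \ref{L:vort}, and $\ell:=4\kappa_1+7$.

\begin{proposition}\label{P:vert}
Assume $n>0$ and \eqref{H2}. Suppose that $\epsilon+\mathcal N+\|(V,\eta)\|_{s+\kappa_1,1}\le\m(t)$ on $[0,T]$, with $\sup\m+\int_0^T\m\le1$. Then, with $C=C(s,\varrho)$,
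\[
\mathcal N(t)\le C\Big(\epsilon+\m(t)^2+\int_0^t\m^2\Big).
\]
\end{proposition}

\subsection{The linearized system}
We assume \eqref{H4} and \eqref{H5}, with $\tau$ so small that $\frac12\le h\le2$. Let $X(t,y,r)$ be the horizontal flow of $V$, and write $f^X(t,y,r):=f(t,X(t,y,r),r)$. Let $\I:=(1+\partial_t)^{-1/2}$ be the convolution in time with $(\pi t)^{-1/2}e^{-t}\mathbf 1_{t>0}$. For $0<\gamma\le1$, set $f_\gamma:=\mathbf 1_{t>0}\,e^{-\gamma t}f^X$ and
\[
\|f\|_{(0)}:=\|f_\gamma\|_{L^2((0,T)\times S)},\qquad \|f\|_*:=\|\I f_\gamma\|_{L^2((0,T)\times S)},\qquad \bb f_j:=\|f\|_*+2^{-j/2}\|f\|_{(0)} .
\]
Since $\I$ and $\I^{-1}$ are causal, $\|f\|_*$ is the norm of $f_\gamma$ in the restriction space $H^{-1/2}((-\infty,T);L^2(S))$. In particular $\|f\|_*\le\|f\|_{(0)}$.

Consider the linear system for $(v,\theta,\chi)\in C^1([0,T];H^1(S))$ and $q\in C^0([0,T];H^1(S))$:
\begin{equation}\label{L}
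\left\{\begin{aligned}
\varrho\,(Dv+\mu\,DW\,\nabla\eta)+\nabla q&=f,\\
\mu\varrho h\,DW+q_r+N^2h\chi&=\sqrt\mu\,g,\\
D\chi&=\theta+k,\\
\nabla\cdot\big(h(v-V_r\chi)\big)+\partial_r(h\theta)&=0,
\end{aligned}\right.\qquad W:=h\theta+\nabla\eta\cdot v,\qquad \theta_{|r=0,1}=0 .
\end{equation}
We write $Y:=(v,\sqrt\mu\,W,N\sqrt h\,\chi)$, $F:=(f,g,Nk)$ and $\mathcal D:=\|v(0)\|+\|(\theta,\chi,\nabla\chi)(0)\|_{0,\infty}$.

\begin{lemma}\label{L:lin}
If $\tau$ is small enough, then for all $\gamma\in(0,1]$,
\begin{equation}\label{lin1}
\gamma\|Y\|_*^2\lesssim\gamma^{-1}\|F\|_*^2+\mathcal D^2+\int_0^T\!\!\int_S\big(\nu+|V_r^X|/N\big)\,|\I Y_\gamma|^2 .
\end{equation}
If moreover $h(v-V_r\chi)$ and $h\chi$ have horizontal spectrum in $\{|\xi|\le2^{j+1}\}$, then
\begin{equation}\label{lin2}
\bb Y_j+2^{-j}\bb{DY}_j\lesssim\|Y\|_*+\bb F_j+\mathcal D .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: Lagrangian form.} We compose all functions with $X$, so that $D$ becomes $\partial_t$. The symbol $\nabla\eta$ stands for $(\nabla\eta)^X$. Let $A:=\partial_yX$, $\beta:=A^{-1}X_r$ and $h_0:=h(0)$. Then $A^{\pm1}$ is bounded, since $bT\le1$, and
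\[
h\det A=h_0,\qquad \beta_t=A^{-1}V_r .
\]
Let $\mathbb H\subset L^2(S)^{d+1}$ be the closed subspace of pairs $(p,\theta)$ such that $h_0(p,\theta)$ is divergence-free and tangent to the walls. It does not depend on time. By the Piola identity, $(p',\theta')\in\mathbb H$ if and only if $h(u',\theta')$ is divergence-free and tangent in the variables $(x,r)$, where
\[
u':=A(p'+\beta\theta').
\]
The constraint in \eqref{L} therefore says that
\begin{equation}\label{vp}
v=A(p+\beta\theta+\beta_t\chi),\qquad (p,\theta)\in\mathbb H .
\end{equation}
With $z':=h\theta'+\nabla\eta\cdot u'$, the momentum equations give
\begin{equation}\label{weak}
\int_Sh_0\big(\varrho\,v_t\cdot u'+\mu\varrho\,W_t\,z'+N^2h\chi\theta'\big)=\int_Sh_0\big(f\cdot u'+\sqrt\mu\,g\theta'\big)\qquad\text{for all }(p',\theta')\in\mathbb H .
\end{equation}

\textbf{Step 2: Extension to $t\in\R$.} Let $\varsigma\in C_c^\infty(-1,1)$ equal $1$ near $0$. We subtract $\varsigma(t)(p,\theta,\chi)(0)$ from $(p,\theta,\chi)$. Denote by $\chi^0$ the last component of the subtracted term. If we take $-\int_0^rN^2h\chi^0$, computed at fixed $x$, as the pressure of this term, it solves \eqref{L} with a source $F^0$ supported in $t\le1$ and satisfying $\|F^0\|_{(0)}\lesssim\mathcal D$. Its contribution to $Y$ obeys the same bound. We may thus assume that the data vanish and that the source is $F-F^0$.

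We extend each coefficient $c\in\{A,h,\nabla\eta,\beta/N\}$ to $t>T$ by
\[
c(T)+\varsigma(t-T)\sum_{i=1}^{k_0}\partial_t^ic(T)\,\frac{(t-T)^i}{i!},
\]
and likewise to $t<0$. Let $\bar t$ be the point of $[0,T]$ nearest to $t$. By \eqref{H5}, for each label $(y,r)$,
\begin{equation}\label{coef}
|\partial_t^ic|\lesssim\w(t):=\big(\nu+|V_r(\bar t)|/N\big)\langle t-\bar t\rangle^{-2}\qquad(1\le i\le k_0).
\end{equation}
As $|DV_r|\lesssim\nu N$, the function $\w$ is a weight in the sense of Appendix \ref{A}, uniformly in the label.

We extend $F^0$ by zero, and $F$ by $F_\gamma(T+t):=-\varsigma(t)F_\gamma(T-t)$. Odd reflection is bounded on $L^2$ and on $H^{-1}$, so $\|\I F_\gamma\|_{L^2(\R\times S)}\lesssim\|F\|_*$.

Because $\mu>0$, equations \eqref{vp}, \eqref{weak} and $\chi_t=\theta+k$ form a linear differential equation in $\mathbb H\times L^2(S)$. Its solution with zero data extends ours to $t\in\R$ and vanishes for $t<0$. For $t>T+1$ the coefficients are constant and $\int h_0(\varrho|v|^2+\mu\varrho W^2+N^2h\chi^2)$ is conserved. After multiplication by $e^{-\gamma t}$, the solution thus belongs to $H^1(\R;L^2(S))$.

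\textbf{Step 3: The multiplier.} In this step all unknowns and sources are multiplied by $e^{-\gamma t}$, so that their time derivatives become $\partial:=\partial_t+\gamma$. We denote the total source by $\bar F=(f,g,Nk)$. Define
\[
\phi(t):=1+\int_t^\infty\big(\langle t'\rangle^{-2}+\langle t'-T\rangle^{-2}\big)dt',\qquad B:=\I^*\phi\,\I,\qquad \p:=\gamma\phi-\tfrac12\phi' .
\]
Then $\p$ is a bounded weight, and for every real $e\in H^1(\R)$,
\begin{equation}\label{pos}
\int\partial e\;Be\,dt=\int\p\,|\I e|^2dt .
\end{equation}
The operator $B$ has order $-1$. The symbol of $B\partial$ is $\phi(t)\,i\xi/\langle\xi\rangle$ modulo order $-1$, so its $\xi$-derivative has order $-2$, one less than for a general symbol of order zero. This is the key cancellation. By \eqref{coef} and Lemma \ref{A1},
\begin{equation}\label{comm}
[B,c]\ \text{ and }\ [B\partial,c]\ \text{ belong to }\w\Psi^{-2}
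\end{equation}
for each coefficient $c$ above, and also for $c=A^{-1}$ and $c=\sqrt h$.

We use \eqref{weak} with $(p',\theta'):=(Bp,B\theta)$, which takes values in $\mathbb H$, and integrate in time. By \eqref{vp}, we have $p=A^{-1}v-\partial(\beta\chi)+\beta k$ and $\theta=\partial\chi-k$. Hence
\[
u'=ABA^{-1}v-A[B\partial,\beta]\chi+A[B,\beta]k .
\]
Let $\mathsf R$ denote any operator in $\w\Psi^{-2}$. Since $\sqrt\mu\,\theta=\sqrt\mu\,(W-\nabla\eta\cdot v)/h$, \eqref{comm} gives
\[
u'=Bv+\mathsf R(Y,\bar F),\qquad \sqrt\mu\,z'=B\sqrt\mu\,W+\mathsf R(Y,\bar F),\qquad hB\partial=\sqrt h\,B\partial\sqrt h+\mathsf R .
\]

We now estimate the time integrals for each fixed label. By \eqref{pos}, the three principal terms on the left of \eqref{weak} add up to at least $c\int\p|\I Y|^2$, with $c>0$. The errors that are quadratic in $Y$ have the form $\int Y\cdot PY$ with $P\in\w\Psi^{-1}$. By Lemma \ref{A1} they are $O(\int\w|\I Y|^2)$. All other terms, including the right-hand side, have the form $\int\bar F\cdot P(Y,\bar F)$ with $P\in\Psi^{-1}$. They are bounded by
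\[
C\,|\p^{-1/2}\I\bar F|_{L^2(\R)}\big(|\p^{1/2}\I Y|_{L^2(\R)}+|\p^{-1/2}\I\bar F|_{L^2(\R)}\big).
\]
Integrating over the labels and using Young's inequality, we obtain
\[
\iint_{\R\times S}\p\,|\I Y|^2\lesssim\iint_{\R\times S}\w\,|\I Y|^2+\iint_{\R\times S}\p^{-1}|\I\bar F|^2 .
\]
For $t<0$ we have $\I Y=0$. For $t>T$ we have $\w\lesssim\tau\langle t-T\rangle^{-2}\lesssim\tau\p$, so this part is absorbed. We use $\p\ge\gamma$ for the source $F$. For $F^0$ we use $\p\ge\frac12\langle t\rangle^{-2}$ and the exponential decay of the kernel of $\I$. This proves \eqref{lin1}.

\textbf{Step 4: Time derivatives.} We return to the original unknowns on $[0,T]$. The spectral assumption and the constraint give
\[
\|\theta\|_{0,\infty}+\|N\nabla_x(h\chi)\|\lesssim2^j\|Y\|,
\]
and hence $\|(1+N)\theta\|\lesssim2^j\|Y\|$. Take $(p',\theta')=(p_t,\theta_t)$ in \eqref{weak}. Differentiating \eqref{vp}, we see that
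\[
|v_t-u'|+\sqrt\mu\,|W_t-z'|\lesssim|Y|+|F|+(1+N)|\theta| .
\]
In the variables $(x,r)$ we have $h\theta'=-\nabla\cdot\int_0^rhu'$, so the buoyancy term is $O(\|N\nabla_x(h\chi)\|\,\|u'\|)$. Together with the equation for $\chi$, this gives $\|DY\|\lesssim2^j\|Y\|+\|F\|$ at each time.

Let $\bar Y$ equal $Y_\gamma$ on $(0,T)$ and $e^tY(0)$ for $t\le0$. Let $|\cdot|_\alpha$ be the norm of $H^\alpha((-\infty,T);L^2(S))$. We have shown that $|\bar Y|_1\lesssim2^j|\bar Y|_0+\|F\|_{(0)}$. Moreover $|\bar Y|_{-1/2}\lesssim\|Y\|_*+\mathcal D$ and $|\bar Y|_0\lesssim|\bar Y|_{-1/2}^{2/3}|\bar Y|_1^{1/3}$. It follows that
\[
2^{-(\alpha+1/2)j}\,|\bar Y|_\alpha\lesssim\|Y\|_*+\mathcal D+2^{-3j/2}\|F\|_{(0)}
\]
for $\alpha=1$, and then for all $\alpha\in[-\frac12,1]$ by interpolation. The cases $\alpha=0,\frac12,1$ give \eqref{lin2}.
\end{proof}

\subsection{Proof of Proposition \ref{P:high}}
Let $\nu_j:=\min(\nu j,\tau)$. In $\bb\cdot_j$ we take $\gamma=\gamma_j:=K\nu_j$, where $K\ge1$ is fixed below and $K\tau\le\frac12$. Then $e^{\gamma_jT}\le2^j$, and the norms with neighbouring indices are equivalent, with constants independent of $K$. Put $U:=(V,\sqrt\mu\,w,N\eta)$ and
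\[
\mathcal Q:=b\nu^{-1/2}+\sup_{j\ge1}2^{\sigma j}\big(\bb{U_j}_j+2^{-j}\bb{DU_j}_j\big).
\]
This quantity is finite by the regularity of the solution. We show that $\mathcal Q\lesssim b\nu^{-1/2}$. For $j<20$ the required bound follows from \eqref{H5}, so let $j\ge20$. We use \eqref{H6} with $L=2\sigma j$.

\smallskip
\textbf{Step 1: Remainders.} We write $\Rem$ for any term such that $\bb\Rem_j\lesssim\nu_j2^{-\sigma j}\mathcal Q$. With the notion of size of Lemma \ref{A2}, the following terms are of this type.
\begin{enumerate}[label=(R\arabic*)]
\item $\mathsf O\tilde U$, $2^{-j}\mathsf O\nabla\tilde U$ and $2^{-j}\mathsf OD\tilde U$, if the operator $\mathsf O$ has size $\nu_j$.
\item Any term that is $O(b\nu2^{-\sigma j})$ in $L^\infty(0,T;L^2(S))$, because $T\le1/\nu$.
\item $[\Delta_j,c]\tilde U$, $[\Delta_j,c]D\tilde U$ and $D([\Delta_j,c]\tilde U)$, if $c$ is a component of $\mathbf c$ or of $\nabla\eta$.
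\end{enumerate}
Let us check (R3). The parts of the first two terms due to $\mathbf c^<$ or $\nabla\eta$ fall under (R1). Those due to $\mathbf c^>$ fall under (R2), since $|(\tilde U,D\tilde U)|_{L^2_x}\lesssim b(1+N)$. For the third term, use in addition that $[D,[\Delta_j,c]]$ has size $\nu$, by \eqref{H5}.

Spectral localization gives
\begin{equation}\label{bony}
\Delta_j(fg)=\Delta_j(f\tilde g)+\Delta_j(g\tilde f)+\mathcal E,\qquad \mathcal E:=\Delta_j\Big(\sum_{i,i'\ge j+4}f_i\,g_{i'}-\tilde f\tilde g\Big).
\end{equation}
We apply this with $f,g$ among $V,\nabla V,\nabla w,\nabla\eta,a,\eta_r$, at most one of them being $\eta_r$. Note that $\|\eta_r\|_{s',0}\lesssim\nu$, by \eqref{H6} with $L=1$. Both factors in $\mathcal E$ have frequency at least $2^{j-4}$. Thus $\mathcal E$ and $D\mathcal E$ are $O(b\nu2^{-(2s'-5)j})$ in $L^2(S)$, and fall under (R2). We denote all such terms by $\mathcal E$. In particular,
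\begin{equation}\label{Dj}
(Df)_j=Df_j+[\Delta_j,V]\cdot\nabla\tilde f+\Delta_j(\nabla f\cdot\tilde V)+\mathcal E=Df_j+\Rem\qquad\text{for }f=V,\ \sqrt\mu\,w,\ \sqrt\mu\,\eta .
\end{equation}
In the last case we used $b\sqrt\mu\le M\nu N$.

\smallskip
\textbf{Step 2: Good unknowns.} In the manner of Alinhac \cite{Al}, see also \cite{F}, we define
\begin{gather*}
h\chi:=\eta_j,\qquad h\theta:=\partial_t\eta_j+\nabla\cdot\Delta_j(V\tilde\eta),\\
h(v-V_r\chi):=\Delta_j(hV)-\partial_r\Delta_j(V\tilde\eta),\qquad q:=\psi_j+\mu\varrho\,\Delta_j(a\tilde\eta).
\end{gather*}
The constraint, the boundary condition and the spectral assumption of Lemma \ref{L:lin} hold exactly. As $Dh=-h\nabla\cdot V$, the third equation of \eqref{L} holds with $k=-h^{-1}\nabla\cdot([\Delta_j,V]\tilde\eta)$, so that $Nk=\Rem$. Applying \eqref{bony} to $\eta_rV$ and to $V\cdot\nabla\eta$, we find
\begin{align*}
h(v-V_j)&=[\Delta_j,\eta_r]\tilde V-[\Delta_j,V_r/N]\,N\tilde\eta+\mathcal E,\\
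W-w_j&=\Delta_j(\tilde\eta\,\nabla\cdot V)-[\Delta_j,\nabla\eta]\cdot\tilde V+\nabla\eta\cdot(v-V_j)+\mathcal E .
\end{align*}
We have $\sqrt\mu D\tilde\eta=\sqrt\mu\,\tilde w+\Rem$ by \eqref{Dj}. So (R1)--(R3) yield
\begin{equation}\label{good}
v-V_j,\quad D(v-V_j),\quad \sqrt\mu\,(W-w_j),\quad \sqrt\mu\,D(W-w_j)\quad\text{are of type }\Rem .
\end{equation}

Next apply $\Delta_j$ to the momentum equations of \eqref{E}. By \eqref{bony} and the definition of $q$,
\begin{align*}
\varrho\big((DV)_j+\mu a_j\nabla\eta\big)+\nabla q&=\mu\varrho\big(\Delta_j(\tilde\eta\nabla a)-[\Delta_j,\nabla\eta]\tilde a+\mathcal E\big),\\
\mu\varrho h\,a_j+q_r+N^2\eta_j&=\mu\big(\nu^2\eta_j+\Delta_j(\tilde\eta\,\partial_r(\varrho a))-\varrho[\Delta_j,\eta_r]\tilde a+\varrho\,\mathcal E\big).
\end{align*}
By \eqref{Dj} and \eqref{good}, $(DV)_j=Dv+\Rem$, $\sqrt\mu\,a_j=\sqrt\mu\,DW+\Rem$ and $\sqrt\mu\,\tilde a=\sqrt\mu\,D\tilde w+\Rem$. From $a_r=Dw_r+V_r\cdot\nabla w$ and \eqref{H1}, the coefficient $\sqrt\mu\,\partial_r(\varrho a)$ and its material derivative are $O(b\sqrt\mu(1+n))$, which is $O(\nu N)$ by \eqref{H4}. Finally, $\sqrt\mu\,\nu^2\le\nu N$. Therefore \eqref{L} holds with $F=\Rem$. Moreover, \eqref{H4} and \eqref{etat} give $\mathcal D\lesssim b2^{-\sigma j}$.

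\smallskip
\textbf{Step 3: Absorption.} For all $(t,r)$ we have $|Y|_{L^2_x}\lesssim b(1+N)$. The same holds for $\I Y_\gamma$, since the kernel of $\I$ has mass one. By \eqref{H6}, the last term in \eqref{lin1} is therefore at most
\[
C\nu_j\|Y\|_*^2+Cb^2\,2^{-2\sigma j}.
\]
For large $K$, its first part is absorbed by $\gamma_j\|Y\|_*^2$. We get $2^{\sigma j}\|Y\|_*\lesssim K^{-1}\mathcal Q+b\nu^{-1/2}$. By \eqref{lin2} and \eqref{good},
\[
\mathcal Q\le C(K^{-1}+\tau)\,\mathcal Q+Cb\nu^{-1/2}.
\]
Choosing $K$ large and then $\tau_0$ small gives $\mathcal Q\lesssim b\nu^{-1/2}$.

Since $e^{\gamma_jT}\le2^j$, both $U_j$ and $DU_j$ are $O(b\nu^{-1/2}2^{(5/2-\sigma)j})$ in $L^2((0,T)\times S)$. Integrating $\frac{d}{dt}\|U_j\|^2$ gives the same bound for $U_j$ in $L^\infty(0,T;L^2(S))$. We sum over $j\ge1$, and use \eqref{H5} for $j=0$. \qed

\subsection{Proof of Proposition \ref{P:vert}}
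We use Lemma \ref{L:vort} with $\s=s+\kappa_1$ throughout.

\smallskip
\textbf{Step 1: Horizontal derivatives.} Let $P:=hV-\Vb$. The field $(P,\eta_t)$ is divergence-free and tangent to the walls, and
\[
\varrho P_t+\nabla\psi=\varrho\big(\partial_t(\eta_rV)-V\cdot\nabla V-\mu a\nabla\eta\big),\qquad \mu\varrho\,\eta_{tt}+\psi_r+n\eta=\mu\varrho\,(\eta_{tt}-ha).
\]
In the norm $\|\cdot\|_{s+3,0}$, the right-hand sides are $O(\m^2)$ and $O(\mu\m^2)$. Apply $\partial^\alpha$ for $|\alpha|\le s+3$ and test against $\partial^\alpha(P,\eta_t)$. Since $V-\Vb=P-\eta_rV$, we obtain
\begin{equation}\label{hor}
\|(V-\Vb,\eta)\|_{s+3,0}\lesssim\mathfrak e:=\epsilon+\m^2+\int_0^t\m^2 .
\end{equation}

\textbf{Step 2: The energy functional.} Let $\Sop:=-n^{-1}\nabla_\mu\cdot\varrho\nabla_\mu$ with Dirichlet conditions. It is positive and self-adjoint for $\langle f,g\rangle:=\int_Snfg$, and it commutes with $\nabla$. Rescaling $x$ shows that $\|\nabla_\mu^2f\|\lesssim\|\Sop f\|$ uniformly in $\mu$.

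Fix $|\alpha|\le s$ and put $f:=\partial^\alpha(\Omega-(\varrho\Vb)')/n$ and $e:=\partial^\alpha\eta$. From \eqref{etat} and \eqref{struct},
\[
f_t+V\cdot\nabla f=\nabla e+F_1,\qquad n\,\Sop e_t=n\nabla\cdot f+\partial_r\big(\varrho\,(V\cdot\nabla e_r+F_2)\big)+F_3,
\]
where
\[
nF_1=\partial^\alpha G_2-[\partial^\alpha,V]\cdot\nabla\Omega,\qquad F_2=[\partial^\alpha,V]\cdot\nabla\eta_r+\partial^\alpha(\eta_r\nabla\cdot V),\qquad F_3=\partial^\alpha\big(\mu\varrho\Delta(V\cdot\nabla\eta)-\nabla\cdot G_1\big).
\]
The $g_i'$ vanish on the walls, so Lemma \ref{B1} gives $\|G_i\|_{\B_0^s}\lesssim\m^2$ and $\|\Omega-(\varrho\Vb)'\|_{\B_0^s}\lesssim\m$. Hence
\[
\|F_1\|_{\B_0}+\|F_2\|_{\B}+\|F_3\|\lesssim\m^2 .
\]
For $\lambda\ge1$, write $g^\flat:=(1+\lambda^{-2}\Sop)^{-1}g$ and $g^\sharp:=g-g^\flat=\lambda^{-2}\Sop g^\flat$. Define
\[
E:=\lambda\langle f,f^\sharp\rangle+\lambda\langle\Sop e,e^\sharp\rangle\simeq\lambda\|f^\sharp\|^2+\lambda^{-1}\|\nabla_\mu f^\flat\|^2+\lambda\|\nabla_\mu e^\sharp\|^2+\lambda^{-1}\|\Sop e^\flat\|^2 .
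\]
The quantity $\lambda\langle g,g^\sharp\rangle$ is the minimum of $\int\lambda n|g-g_1|^2+\lambda^{-1}\varrho|\nabla_\mu g_1|^2$ over $g_1\in H^1_0(S)$. Its supremum over $\lambda$ is thus equivalent to $\|g\|_{\B_0}^2$. It follows that
\[
\|f\|_{\B_0}^2+\|e_r\|_{\B}^2\lesssim\sup_\lambda E,\qquad E(0)\lesssim\|f(0)\|_{H^1}^2+\|\Sop e(0)\|^2\lesssim\epsilon^2 .
\]
No boundary condition on $f(0)$ is needed here.

\smallskip
\textbf{Step 3: Its evolution.} The linear terms cancel exactly, and
\[
\tfrac12E'=\lambda\langle F_1,f^\sharp\rangle-\lambda\int\varrho F_2\,e_r^\sharp+\lambda\int F_3\,e^\sharp-\lambda\langle V\cdot\nabla f,f^\sharp\rangle-\lambda\int\varrho\,(V\cdot\nabla e_r)\,e_r^\sharp .
\]
The first three terms are $O(\m^2E^{1/2})$. For the first, use the Cauchy--Schwarz inequality for the positive form $\lambda\langle g,g^\sharp\rangle$. For the other two, use $\lambda^{1/2}\|e_r^\sharp\|+\lambda^{3/2}\|e^\sharp\|\lesssim E^{1/2}$. In the second term one splits $F_2$ as in the definition of $\B$, and integrates its $H^1$ part by parts.

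In the last two terms we split $f=f^\sharp+f^\flat$ and $e=e^\sharp+e^\flat$. The $\sharp$ parts give $O(\m E)$ after a horizontal integration by parts. For the $\flat$ parts, the spectral theorem and the one-dimensional Gagliardo--Nirenberg inequality give
\[
\|\nabla f^\flat\|_{0,\infty}+\|\nabla e_r^\flat\|_{0,\infty}\lesssim\lambda^{1/2}\big(\|\nabla f\|+\|\nabla_\mu\nabla e\|\big)\lesssim\lambda^{1/2}\m .
\]
We also have $\|V_r\|_{L^2_rL^\infty_x}\lesssim\m$. Therefore
\[
\lambda\langle V\cdot\nabla f^\flat,f^\sharp\rangle=\lambda^{-1}\int\varrho\,\nabla_\mu(V\cdot\nabla f^\flat)\cdot\nabla_\mu f^\flat=O(\m E+\m^2E^{1/2}).
\]
Similarly, since $\partial_r(\varrho e_r^\flat)=-n\Sop e^\flat-\mu\varrho\Delta e^\flat$,
\[
\lambda\int\varrho\,(V\cdot\nabla e_r^\flat)\,e_r^\sharp=\lambda^{-1}\int\Big(V\cdot\nabla\big(n\Sop e^\flat+\mu\varrho\Delta e^\flat\big)-\varrho V_r\cdot\nabla e_r^\flat\Big)\Sop e^\flat=O(\m E+\m^2E^{1/2}).
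\]
Gr\"onwall's lemma gives $E^{1/2}\lesssim\mathfrak e$, uniformly in $\lambda$. Thus $\|\Omega-(\varrho\Vb)'\|_{\B_0^s}+\|\eta_r\|_{\B^s}\lesssim\mathfrak e$.

Finally, \eqref{etat} and \eqref{hor} give $\|w\|_{s+2,1}\lesssim\mathfrak e$. The first identity in \eqref{struct} then bounds $\|V_r-\Vb'\|_{s,0}$ by $C\mathfrak e$. By Lemma \ref{B1}(i), the same bound holds for $V-\Vb$ and $\nabla w$ in $\B_0^s$. The same identity now gives $\|V_r-\Vb'\|_{\B_0^s}\lesssim\mathfrak e$. \qed

\section{Conclusion}\label{S4}

\subsection{Proof of Theorem \ref{T1}}
The function $\mathcal N$ is continuous, and $\mathcal N(0)\lesssim\epsilon$. Let $b:=C_0\epsilon$. We will choose $C_0$ large, $\tau$ small, and then $\epsilon_0$ so small that $b\le\tau$. The constants below do not depend on these choices. Assume that the solution exists and satisfies $\mathcal N\le b$ on $[0,T]$, with $T\le\tau/b$.

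We apply Proposition \ref{P:high} with $\nu=b$, $s'=s-\kappa$ and $\sigma=s+\ell-4$. The condition $\sigma\le2s'-8$ holds if $s_*$ is large. Here $N$ is bounded above and below, so \eqref{H4} follows from \eqref{H2}. Lemma \ref{L:vort} with $\s=s$ and $\m=Cb$ gives \eqref{H5} and $\frac12\le h\le2$. For \eqref{H6}, take
\[
\mathbf c^<:=\big(\mathbb E_L\eta_r,\ N^{-1}(\Vb'+\mathbb E_L(V_r-\Vb'))\big)
\]
and use Lemma \ref{B1}(iii), together with the fact that the averaging operator $\mathbb E_L$ is a contraction on $L^\infty_r$. Thus $\mathcal M:=\|(V-\Vb,\eta)\|_{s+4\kappa_1,0}$ satisfies
\[
\sup_{[0,T]}\mathcal M^2+\int_0^T\mathcal M^2\lesssim b .
\]
By Lemma \ref{B1}(iv), we may take $\m:=C(b+b^{3/4}\mathcal M^{1/4})$ in Proposition \ref{P:vert}. Indeed, H\"older's inequality and $T\le\tau/b$ give
\[
\sup\m\lesssim b^{7/8},\qquad \int_0^T\m\lesssim\tau^{7/8},\qquad \int_0^T\m^2\lesssim b\,\tau^{3/4}.
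\]
Hence $\mathcal N\le C(\epsilon+b^{7/4}+b\tau^{3/4})\le b/2$ on $[0,T]$. By continuity and Lemma \ref{L:cont}, the solution exists and satisfies $\mathcal N\le b$ up to the time $\tau/b$. This proves the theorem with $\tau_*=\tau/C_0$. \qed

\subsection{Proof of Corollary \ref{C1}}
The argument is a decoupling of the kind studied in \cite{La2}. It uses only the bound on $(V,\eta)$ in \eqref{bound} and Lemma \ref{L:vort}, and not the smallness of $\tau_*$. Remainders $O(\cdot)$ are measured in $H^{s-\kappa}(\R)$, uniformly in time.

The $\phi_m$, $m\ge1$, form an orthonormal basis of $L^2(n\,dr)$. The $c_m\phi_m'$ form an orthonormal basis of the orthogonal complement of $1/\varrho$ in $L^2(\varrho\,dr)$. By \eqref{etat}, $\int_0^1hV\,dr=0$, so the component of $V$ along $1/\varrho$ is $O(\epsilon^2)$. Set
\[
u_m:=\frac12\int_0^1(n\eta\phi_m+c_m\varrho V\phi_m')\,dr,\qquad (\eta^L,V^L):=\sum_{0<|l|\le L}u_l\,(\phi_l,c_l\phi_l').
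\]
An integration by parts and Bessel's inequality give $\sum_mc_m^{-2}|u_m|_{H^s}^2\lesssim\|(V,\eta)\|_{s,1}^2\lesssim\epsilon^2$. Hence
\begin{equation}\label{tail}
\|(\eta-\eta^L,V-V^L)\|_{s,0}\lesssim c_L\epsilon+\epsilon^2,\qquad \|\eta^L\|_{s,1}\lesssim\epsilon .
\end{equation}
Likewise $\|\partial_t^2(\eta-\eta^L)\|_{s-\kappa,0}\lesssim c_L\epsilon$. Projecting \eqref{E} and using $\mu\le\epsilon$, we find
\begin{equation}\label{mode}
(\partial_t+c_m\partial_x)u_m=-\frac{c_m}{2}\,\partial_x\int_0^1\varrho\Big(\big(c_m\eta_rV+\tfrac12V^2\big)\phi_m'+\mu\,\eta_{tt}\phi_m\Big)dr+O_m(\epsilon^3).
\end{equation}
The right-hand side and its time derivative are $O_m(\epsilon^2)$.

Fix $m$ and $L\ge|m|$. Replacing $(\eta,V)$ by $(\eta^L,V^L)$ in \eqref{mode} costs $O_m(c_L\epsilon^2+\epsilon^3)$. To see this, use \eqref{tail} and integrate by parts the term containing $\partial_r(\eta-\eta^L)$. We may also replace $\mu\partial_t^2u_l$ by $\mu c_l^2\partial_x^2u_l$, at the cost $O_L(\epsilon^3)$. The terms containing only $u_m$ are then those of \eqref{kdv}. The others are of two kinds.
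\begin{itemize}[leftmargin=*]
\item Terms $\partial_x(u_lu_{l'})$ with $l\ne l'$. One has $|f(x-c_lt)g(x-c_{l'}t)|_{L^2(\R^2)}=|c_l-c_{l'}|^{-1/2}|f|_{L^2}|g|_{L^2}$. With Duhamel's formula for \eqref{mode}, this shows that these terms are $O_L(\epsilon^2)$ in $L^2_{t,x}$. So they are $O_L(\epsilon^{3/2})$ in $L^1(0,\tau_*/\epsilon;L^2)$.
\item Terms $\partial_xg$ with $g=u_l^2$ or $g=\mu\partial_x^2u_l$, and $l\ne m$. Here $g=O_L(\epsilon^2)$ and $(c_m-c_l)\partial_xg=(\partial_t+c_m\partial_x)g+O_L(\epsilon^3)$. They are removed by adding a multiple of $g$ to $u_m$.
\end{itemize}
We obtain a function $\hat u=u_m+O_L(\epsilon^2)$ which solves \eqref{kdv} with a residual at most $C_mc_L\epsilon+C_L\epsilon^{3/2}$ in $L^1_tL^2_x$. The $L^2$ estimate for $\hat u-U_m$ involves only $|\partial_x\hat u|_{L^\infty}\lesssim\epsilon$. Therefore
\[
\limsup_{\epsilon\to0}\ \epsilon^{-1}\sup_t|u_m-U_m|_{L^2}\le C_mc_L ,
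\]
and the right-hand side tends to $0$ as $L\to\infty$. The tails of the series are uniformly small, by \eqref{tail} and the conservation of $|U_m|_{L^2}$. This proves the first statement.

For the second, take $\mu=\epsilon^2$, $V_\ini=w_\ini=0$ and $\eta_\ini=\epsilon f(x)\phi_m(r)$, with $0\ne f\in C_c^\infty(\R)$ such that \eqref{H2} holds. The dispersive term is now $O(\epsilon^3)$ and can be put in the residual. So the argument above shows that $\epsilon^{-1}u_m(t/\epsilon,x+c_mt/\epsilon)$ converges in $L^2$ to the solution of a Burgers equation with datum $f/2$, for all $t\le\tau_*$ before its breaking time. By \eqref{bound}, that solution is bounded in $H^s$ uniformly for such $t$. Hence $\tau_*$ is smaller than the breaking time, which is finite. For $\varrho=e^{-r}$, integrations by parts give $\int\varrho\,\phi_1'^{\,3}=\frac16c_1^{-2}\int\varrho\,\phi_1^3\neq0$. \qed

\subsection{Proof of Theorem \ref{T2}}
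Let $s=s_*$. By \eqref{Om1}, we have $\Omega=n\Theta$ at all times, where
\begin{equation}\label{transp}
\Theta_t+(V\Theta)_x=\big(\eta-\tfrac12V^2-\tfrac\mu2w^2\big)_x,\qquad \partial_t\eta_r+(V\eta_r)_x=-V_x .
\end{equation}
Let $b:=C_0\epsilon$, and assume that $\|(V,\eta_r,\Theta)\|_{s,\infty}\le b$ on $[0,T]$, with $T\le T_0$. Since $\max n\ge\rho_1-\rho_2$, both $b$ and $b^2\max n$ are as small as we wish if $c$ is chosen after $C_0$.

\smallskip
\textbf{Step 1: Horizontal regularity.} Lemma \ref{L:time} and \eqref{transp} bound the time derivatives of $V,w,\eta,\eta_r,\Theta$ by $Cb$ in $L^\infty_rH^{s-\kappa}_x$. By \eqref{Vr},
\begin{equation}\label{shear}
|\partial_t^kV_r(t,\cdot,r)|_{H^{s-\kappa}}\le Cb\,(n(r)+\mu)\qquad(k\le k_0+1),
\end{equation}
where $C$ depends only on $\rho_1,\rho_2$. Suppose that $b\le\nu^2$ and $b^2\max n\le\nu^2$. Then $b(n+\sqrt\mu)\le2\nu N$, and \eqref{H4}--\eqref{H6} hold with $\mathbf c^>=0$, $\sigma=s+\ell-4$ and $M=M(\rho_1,\rho_2)$. We take $\tau=\tau_0$ and $\nu=\tau_0/T_0$. From now on, constants may depend on $T_0$ but not on $C_0$.

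Proposition \ref{P:high} gives $\|V\|_{s+4\kappa_1,0}\lesssim b$. The energy $\int\varrho h(V^2+\mu w^2)+n\eta^2$ is conserved, so $\|V\|\lesssim\epsilon$. By interpolation, for an absolute $\omega\in(0,1)$,
\[
\|V\|_{s+5,0}\lesssim\epsilon_1:=\epsilon^\omega b^{1-\omega}.
\]

\textbf{Step 2: Bounds on every isopycnal.} For each $r$, the tame estimates for \eqref{transp} give
\begin{equation}\label{layer}
\begin{aligned}
|\eta_r|_{H^k}&\lesssim\epsilon+\int_0^t|V|_{H^{k+1}}\,dt',\\
|\Theta|_{H^k}&\lesssim\epsilon+\int_0^t\big(|\eta|_{H^{k+1}}+b\,|(V,w)|_{H^{k+1}}\big)\,dt',
\end{aligned}\qquad s\le k\le s+4 .
\end{equation}
The first inequality and \eqref{etat} yield
\[
\|\eta_r\|_{s+4,0}+\|\eta\|_{s+4,\infty}+\|\eta_t\|_{s+3,\infty}+\|w\|_{s+3,0}\lesssim\epsilon_1 .
\]
Since $b\,|n|_{L^2}\lesssim b(\max n)^{1/2}\le1$, the second gives $\int_0^1n|\Theta|_{H^{s+2}}\,dr\lesssim\epsilon_1$. Now \eqref{Omega} can be written
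\[
\partial_r\Big(\varrho\big((1+\mu\eta_x^2)V+\mu\eta_t\eta_x\big)\Big)=n\Theta+\mu\varrho\,(hw)_x .
\]
The right-hand side is $O(\epsilon_1)$ in $L^1_rH^{s+2}_x$. Hence $\|(V,w)\|_{s+2,\infty}\lesssim\epsilon_1$. Returning to \eqref{layer}, we get
\[
\|(V,\eta_r,\Theta)\|_{s,\infty}\le C\epsilon_1=CC_0^{-\omega}b\le b/2
\]
for large $C_0$. By continuity and Lemma \ref{L:cont}, the solution exists on $[0,T_0]$ and obeys the stated bound.

\smallskip
\textbf{Step 3: Convergence.} Let $(\hat\zeta,\hat V_1,\hat V_2):=(\eta_{|r=r_0},V_{|r=0},V_{|r=1})$. By \eqref{shear}, Fubini's theorem and the bound on $\eta_r$,
\[
\int_0^{r_0}|V-\hat V_1|_{H^4}\,dr+\int_{r_0}^1|V-\hat V_2|_{H^4}\,dr+\int_0^1n\,|\eta-\hat\zeta|_{H^4}\,dr\lesssim\epsilon(\mu+\delta).
\]
On the other hand, \eqref{E} implies the exact identities
\begin{gather*}
\partial_t\hat\zeta+\partial_x\int_0^{r_0}hV\,dr=0,\qquad \int_0^1hV\,dr=0,\\
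\partial_t(\rho_1\hat V_1-\rho_2\hat V_2)+\partial_x\Big(\tfrac12\rho_1\hat V_1^2-\tfrac12\rho_2\hat V_2^2+\int_0^1(n\eta+\mu\varrho ha)\,dr\Big)=0 .
\end{gather*}
As $\int_0^{r_0}h\,dr=r_0+\hat\zeta$, the triple $(\hat\zeta,\hat V_1,\hat V_2)$ satisfies \eqref{two} up to $O(\epsilon(\mu+\delta))$ in $H^3$. So $(\hat\zeta,\rho_1\hat V_1-\rho_2\hat V_2)$ solves the corresponding strictly hyperbolic $2\times2$ system with a residual of this size. For small $\epsilon$, the exact solution of that system exists on $[0,T_0]$, and the usual $H^2$ stability estimate for symmetrizable systems concludes the proof. \qed

\appendix
\section{Commutator estimates}\label{A}
We call a function $\w>0$ on $\R$ a \emph{weight} if $\w(t)\le C\langle t-t'\rangle^3\w(t')$. We write $\w\Psi^m$ for the pseudodifferential operators in $t$ whose symbols satisfy $|\partial_t^i\partial_\xi^lp(t,\xi)|\lesssim\w(t)\langle\xi\rangle^{m-l}$, and $\Psi^m$ when $\w=1$.

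\begin{lemma}\label{A1}
Let $\w$ and $\p$ be weights.
\begin{enumerate}[label=(\roman*)]
\item The classes are stable under adjunction. Under composition, weights multiply and orders add.
\item If $P\in\w\Psi^{-1}$, then $|\int fPg|\lesssim|\w^{1/2}\I f|_{L^2}|\w^{1/2}\I g|_{L^2}$. If $P\in\Psi^{-1}$, then $|\int fPg|\lesssim|\p^{-1/2}\I f|_{L^2}|\p^{1/2}\I g|_{L^2}$.
\item If $P\in\Psi^0$ has a symbol $p$ with $\partial_\xi p$ of order $-2$, and if $|c^{(i)}|\lesssim\w$ for $i\ge1$, then $[P,c]\in\w\Psi^{-2}$. The bounds do not depend on $|c|_{L^\infty}$.
\end{enumerate}
The finitely many estimates of this kind used in Lemma \ref{L:lin} involve at most an absolute number $k_0$ of derivatives of the coefficients.
\end{lemma}

\begin{proof}
By mollification, a weight is equivalent to a smooth one with $|\w^{(i)}|\lesssim\w$. Then (i), and the $L^2$ boundedness of $\Psi^0$, are the symbolic calculus for the metric $dt^2+\langle\xi\rangle^{-2}d\xi^2$, see \cite[Sections 18.5--18.6]{H}. Part (ii) follows, since $\I^{-1}\in\Psi^{1/2}$. For (iii), write $c(t')-c(t)=(t'-t)\int_0^1c'(t+\lambda(t'-t))\,d\lambda$ and integrate by parts in $\xi$. The commutator then has the amplitude
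\[
-i\,\partial_\xi p(t,\xi)\int_0^1c'(t+\lambda(t'-t))\,d\lambda .
\]
It has order $-2$, with bounds $C\w(t)\langle t-t'\rangle^3$, and the usual reduction of amplitudes to symbols applies. Each continuity statement of the calculus involves finitely many seminorms. The estimates therefore extend to coefficients of finite smoothness by mollification.
\end{proof}

Assume now \eqref{H5}. An operator $\mathsf O(t,r)$ on $L^2(\R^d)$ is said to have \emph{size} $\lambda$ if $\mathsf O$ and $[D,\mathsf O]$ have norm $O(\lambda)$, uniformly in $(t,r)$.

\begin{lemma}\label{A2}
An operator of size $\lambda$ satisfies $\bb{\mathsf Of}_j\lesssim\lambda\bb f_j$. Fourier multipliers with symbol $\varphi(2^{-j}\xi)$, $\varphi\in C_c^\infty$, have size $1$. The operators $2^j[\Delta_j,c]$ and $2^j[D,[\Delta_j,c]]$ have respective sizes
\[
\sup_t\|(c,c_t)\|_{5,\infty}\qquad\text{and}\qquad\sup_t\big(\|(c_t,c_{tt})\|_{5,\infty}+b\|c\|_{5,\infty}\big).
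\]
\end{lemma}

\begin{proof}
After conjugation by the flow, $\mathsf O$ is bounded and Lipschitz in time. Extended by constants outside $[0,T]$, it acts on $H^\alpha(\R;L^2(S))$ for $|\alpha|\le1$, and hence on the restriction spaces. This gives the first claim.

If $\mathsf O$ has kernel $K(x,x')$, then $[D,\mathsf O]$ has kernel
\[
\big(\partial_t+V(x)\cdot\nabla_x+V(x')\cdot\nabla_{x'}+\nabla\cdot V(x')\big)K .
\]
Apply this to $2^{jd}K_0(2^j(x-x'))$, with $K_0$ in the Schwartz class, and to its product with $c(x')-c(x)$. Each derivative of $K_0$ comes with a difference $V(x)-V(x')=O(b|x-x'|)$, and each difference $g(x')-g(x)$ is turned into $Dg(x')-Dg(x)$. Schur's test gives the remaining claims.
\end{proof}

\section{The spaces $\B$ and $\B_0$}\label{B}
Let $\mathbb E_L$ denote averaging in $r$ over the intervals $[i4^{-L},(i+1)4^{-L})$.

\begin{lemma}\label{B1}
The following estimates hold uniformly in $\mu$.
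\begin{enumerate}[label=(\roman*)]
\item $\|f\|\le\|f\|_{\B}\le\|f\|_{\B_0}\lesssim\|f\|_{H^1(S)}$.
\item Multiplication by $c$ has norm $O(\|c\|_{3,1})$ on $\B$ and on $\B_0$. The same holds from $\B$ to $\B_0$ if $c$ vanishes on the walls.
\item $\|f-\mathbb E_Lf\|\lesssim2^{-L}\|f\|_{\B}$ and $\|\mathbb E_Lf\|_{0,\infty}\lesssim L\|f\|_{\B}$ for $L\ge1$.
\item $\|f\|_{s+k,1}\lesssim(\|f\|_{s,0}+\|f_r\|_{\B^s})^{3/4}\,\|f\|_{s+4k,0}^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $f_1=f\min(1,\lambda r,\lambda(1-r))$ and use $\|f\|_{0,\infty}\lesssim\|f\|_{0,1}$. For (ii), multiply the decomposition of $f$ by $c$, and use $\|c_rf_1\|\le\|c_r\|_{L^2_rL^\infty_x}\|f_1\|_{0,\infty}$.

The first bound in (iii) follows from Poincar\'e's inequality, with $\lambda=4^L$. It implies
\[
\|\mathbb E_{L+1}f-\mathbb E_Lf\|_{0,\infty}\le2^{L+1}\|\mathbb E_{L+1}f-\mathbb E_Lf\|\lesssim\|f\|_{\B},
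\]
and the second bound follows by summation.

For (iv), $\B$ embeds in $B^{1/2}_{2,\infty}((0,1);L^2_x)$ by definition, hence in $H^{1/3}_rL^2_x$. It remains to interpolate between $H^{4/3}_rH^s_x$ and $L^2_rH^{s+4k}_x$.
\end{proof}

\end{document}
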